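\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{example}{Example}
\numberwithin{theorem}{section} \numberwithin{equation}{section}

\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\V}{\mathbb{V}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}

\begin{document}
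\title[Andrews-Gordon series and dormant opers]
{Andrews-Gordon series, conformal blocks modulo $p$, and dormant opers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p=2k+1\geq 5$ be prime. Milas, Mortenson and Ono found that the
characters of the $(2,p)$ Virasoro minimal model detect the
supersingular elliptic curves in characteristic $p$. We show that this is
the genus one case of a theorem about all curves. The bundles of
coinvariants of the model extend over $\Zp$, and modulo $p$ they become
the algebras of functions on Mochizuki's dormant opers, the second order
differential equations with vanishing $p$-curvature. As consequences, we
extend the Eichler-Deuring mass formula to every genus, and we split the
conformal blocks $p$-adically into line bundles away from a divisor. We
also obtain results in characteristic zero: the bundles of conformal blocks
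of the model are nef on $\Mb_{0,n}$, and their determinants are nef on
every $\Mb_{g,n}$.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

A rational conformal field theory attaches a finite dimensional space of
conformal blocks to every pointed algebraic curve. For an elliptic curve,
this space is spanned by the characters of the theory. The characters of
the $(2,2k+1)$ Virasoro minimal model are the Andrews-Gordon series, and
their arithmetic was studied by Milas, Mortenson and Ono \cite{MMO}. They
divided the Wronskian of the derivatives of the characters by the
Wronskian of the characters, and obtained a normalized modular form
$\calF_k$ of weight $2k$. When $p=2k+1\geq5$ is prime, they proved that
\begin{equation}\label{mmo}
\calF_k\equiv 1\pmod p.
\end{equation}
Thus $\calF_k$ lifts the Hasse invariant, and its zeros modulo $p$ are the
supersingular elliptic curves.

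The proof of (\ref{mmo}) is a computation with $q$-series. One would like
to know why a conformal field theory should see curves in characteristic
$p$, and what it sees in higher genus. Here we answer both questions by
identifying the reduction modulo $p$ of the model itself.

We first fix notation. Throughout, $p=2k+1\geq 5$ is prime, and a
\emph{label} is an integer $i$ with $1\leq i\leq k$. Put
$$
c:=-\frac{(3p-4)(p-3)}{p},\qquad h_i:=-\frac{(i-1)(p-1-i)}{2p}.
$$
Let $L(c,h_i)$ be the irreducible Virasoro module over $\Q$ with central
charge $c$, generated by a lowest weight vector $v_i$ of weight $h_i$. Its
character is (see \cite{RC}, \cite{MMO})
\begin{equation}\label{ch}
\ch_{i,k}(q)=q^{h_i-\frac{c}{24}}
\prod_{1\leq n\not\equiv0,\pm i\pmod p}\frac{1}{1-q^n}.
\end{equation}
Since $c$ is not $p$-integral, we rescale the Virasoro generators, and set
$$
\ell_n:=\frac p2\,L_n,\qquad
\bL_i:=\sum_{n_1,\dots,n_s\geq1}\Zp\,\ell_{-n_1}\cdots\ell_{-n_s}v_i
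\ \subset\ L(c,h_i).
$$

Now consider, in characteristic $p$, the differential equation
\begin{equation}\label{ode}
y''=u(x)y,\qquad u(x)=\sum_{n\geq0}u_nx^{n-2},\qquad u_0=\frac{i^2-1}{4}.
\end{equation}
It is called \emph{dormant} if its $p$-curvature vanishes. Over a field,
this means that it has two solutions with nonzero Wronskian. Dormancy is
defined by an ideal $J_i\subset\Fp[u_1,u_2,\dots]$, which is homogeneous
for $\deg u_n=n$. Our starting point is that the product in (\ref{ch}) is
the Hilbert series of the quotient.

\begin{theorem}\label{local}
For every label $i$ there is a graded isomorphism
$$
\bL_i/p\bL_i\cong\Fp[u_1,u_2,\dots]/J_i
$$
which sends $v_i$ to $1$, and under which $\ell_{-n}$ is multiplication by
$u_n$.
\end{theorem}

Our main result is the global version of this statement. Suppose that
$2g-2+n>0$, and let $\bi=(i_1,\dots,i_n)$ be a tuple of labels. The
coinvariants of the modules $L(c,h_{i_j})$ form a vector bundle
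$\V_{g,\bi}$ on the stack $\Mb_{g,n}$ of stable curves over $\Q$ (see
\cite{BFM}, \cite{DGT2}). Its dual is the bundle of \emph{conformal
blocks}. Over smooth curves it has a projectively flat connection
$\nabla$.

An \emph{oper} with labels $\bi$ on a pointed curve is a projective
connection which has the form (\ref{ode}), with $i=i_j$, at the $j$th
marked point. Dormant opers were introduced by Mochizuki \cite{Mo} in his
$p$-adic Teichm\"uller theory. They are parameterized by a finite flat
cover
$$
\pi:Z_{g,\bi}\longrightarrow\Mb_{g,n}\otimes\Fp .
$$
Precise definitions are given in Section~\ref{sect:prelim}.

\begin{theorem}\label{main}
The lattices $\bL_i$ define an extension of $\V_{g,\bi}$ to a vector
bundle on $\Mb_{g,n}$ over $\Zp$, and there is a canonical isomorphism
$$
\V_{g,\bi}\otimes\Fp\ \cong\ \pi_*\calO_{Z_{g,\bi}} .
$$
If $\tau$ is a local vector field on $\M_{g,n}$ over $\Zp$, then
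$\frac p2\nabla_\tau$ preserves this extension. Modulo $p$, it is
multiplication by the accessory parameter of the dormant oper in the
direction $\tau$.
\end{theorem}

The degree of $\pi$ has long been known to obey fusion rules
(see \cite{Mo}, \cite{LO}), and Wakabayashi \cite{Wa1} computed it by
comparing these rules with those of conformal field theory. That
comparison is an equality of numbers, and we use it in our proof. What is
new is the isomorphism. It is also classical that the Virasoro algebra
degenerates to the functions on projective connections as $c\to\infty$
(see \cite{FB}). In Theorem~\ref{main} the central charge is fixed, and it
is large only in the $p$-adic sense.

\begin{example}
Let $g=n=1$ and $i_1=1$. On an elliptic curve with invariant derivation
$\vartheta$ we have $\vartheta^p=A\vartheta$, where $A$ is the Hasse
invariant. The opers without poles are the equations $\vartheta^2y=uy$
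with $u$ constant. Since
$\left(\begin{smallmatrix}0&1\\u&0\end{smallmatrix}\right)^p
=u^k\left(\begin{smallmatrix}0&1\\u&0\end{smallmatrix}\right)$, the
dormant ones are given by (compare \cite{KW})
\begin{equation}\label{igusa}
u^k=A.
\end{equation}
They are distinct on an ordinary curve, and they all coincide on a
supersingular curve. On the Tate curve $A=1$, and
$D=\frac p2\,q\frac{d}{dq}$ reduces to multiplication by $u$. So the monic
operator of order $k$ in $D$ which kills the characters has $p$-integral
coefficients and reduces to $D^k-1$. Its constant term is a multiple of
$\calF_k$, and we recover (\ref{mmo}).
\end{example}

In view of this example, the analogue of the supersingular locus in
arbitrary genus is the discriminant divisor $\calS_{g,\bi}$ of $\pi$. It
consists of the curves on which dormant opers collide. Let $d$ be the
degree of $\pi$. For a boundary divisor $\delta_\Gamma$, let $d_\Gamma(i)$
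be the degree of the part of $\pi$ over $\delta_\Gamma$ with label $i$ at
the node. These integers count labelings of trivalent graphs (see
Section~\ref{sect:prelim}). Write $\lambda$ and $\psi_j$ for the Hodge
class and the cotangent classes.

\begin{theorem}\label{mass}
The divisor $\calS_{g,\bi}$ contains no boundary stratum, and its rational
class is
$$
[\calS_{g,\bi}]=-2c_1(\V_{g,\bi})
=-d\Big(c\lambda+2\sum_{j=1}^nh_{i_j}\psi_j\Big)
+2\sum_\Gamma\sum_{i=1}^kh_i\,d_\Gamma(i)\,\delta_\Gamma .
$$
\end{theorem}

\begin{example}
The discriminant of (\ref{igusa}) is a unit times $A^{k-1}$, and the class
in Theorem~\ref{mass} has degree $k(k-1)/12$. Since $A$ has simple zeros,
this is the Eichler-Deuring formula
$$
\sum_{E\ \mathrm{supersingular}}\frac1{|\mathrm{Aut}(E)|}=\frac{p-1}{24}.
$$
For $p=5$, $g=2$ and $n=0$, the class is
$22\lambda-\frac65\delta_0-\frac25\delta_1$. When $Z_{g,\bi}$ is a curve,
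such a formula amounts to a formula for its genus, a problem studied in
\cite{AMW}.
\end{example}

Away from $\calS_{g,\bi}$, each dormant oper singles out a line of
conformal blocks in characteristic zero.

\begin{theorem}\label{split}
\'Etale locally on the $p$-adic completion of
$\M_{g,n}\setminus\calS_{g,\bi}$, the bundle $\V_{g,\bi}$ is in a unique
way a direct sum of line bundles which are stable under $\frac p2\nabla$.
The summands are indexed by the dormant opers.
\end{theorem}

Theorem~\ref{main} can also be used in the other direction, to prove
results over the complex numbers. For affine Lie algebras, the bundles of
coinvariants in genus zero are globally generated \cite{Fa}, and they are
a basic source of nef divisors on $\Mb_{0,n}$. Choi \cite{Ch} discovered
that the $(2,2k+1)$ models show positivity of the opposite sign, and in
every genus. He showed that the classes
$$
H_{g,\bi}:=-c_1(\V_{g,\bi})
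$$
have nonnegative degree on all \emph{F-curves}, that is, on the one
dimensional boundary strata. The F-conjecture \cite{GKM} then predicts
that they are nef. Choi proved this in many cases, including those with
$k$ small. We prove it whenever $2k+1$ is prime, and in genus zero we
prove it for the vector bundles themselves.

\begin{theorem}\label{nef}
In characteristic zero, the following are true for all $\bi$.
\begin{enumerate}
\item The bundle of conformal blocks $\V_{0,\bi}^\vee$ is a nef vector
bundle on $\Mb_{0,n}$.
\item For every $g$, the class $H_{g,\bi}$ is nef on $\Mb_{g,n}$.
\item The class $H_{g,\bi}$ is ample if and only if it has positive degree
on every F-curve. This is always the case when $n=0$.
\end{enumerate}
\end{theorem}

In Section~\ref{sect:prelim} we collect the facts about opers and
coinvariants that we need. Theorems~\ref{local} and~\ref{main} are proved
in Sections~\ref{sect:local} and~\ref{sect:main}, and
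Theorems~\ref{mass} and~\ref{split} in Section~\ref{sect:disc}. In
Section~\ref{sect:nef} we embed $\pi_*\calO_{Z_{0,\bi}}$ in a constant
matrix algebra, and we deduce Theorem~\ref{nef}.
Section~\ref{sect:conj} contains a conjecture for composite $2k+1$, a case
which our methods do not reach.

\section{Preliminaries on opers and coinvariants}\label{sect:prelim}

For a label $i$, let $\tilde\imath$ be the odd member of $\{i,p-i\}$. A
triple of labels is \emph{admissible} if the three corresponding odd
numbers satisfy the strict triangle inequalities and have sum less than
$2p$. A labeling of the edges and legs of a trivalent graph is admissible
if it is so at each vertex. A stable curve is \emph{totally degenerate} if
every component of its normalization is a line with three special points.
We write $\F$ for an algebraic closure of $\Fp$.

\subsection{Dormant opers}

Let $X\to S$ be a family of nodal curves over $\Zp$, with dualizing sheaf
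$\omega$. Let $P=\sum P_j$ be a sum of disjoint sections in the smooth
locus. Local generators $\vartheta$ of $\omega(P)^{-1}$ act as
derivations. An \emph{oper} assigns to each of them a function
$u_\vartheta$, in such a way that
$$
u_{f\vartheta}=f^2u_\vartheta-\tfrac12f\,\vartheta^2(f)
+\tfrac14\vartheta(f)^2 .
$$
It stands for the equation $\vartheta^2y=u_\vartheta y$. Opers form a
torsor under $\omega^2(2P)$, so they exist on every affine open set. In a
coordinate $x$ we write $u(x)$ for $u_{d/dx}$. A change of coordinate
$\varphi$ replaces it by
\begin{equation}\label{law}
\varphi'(x)^2u(\varphi(x))-\tfrac12\{\varphi,x\},\qquad
\{\varphi,x\}:=\frac{\varphi'''}{\varphi'}
-\frac32\Big(\frac{\varphi''}{\varphi'}\Big)^2 .
\end{equation}

In characteristic $p$, the oper is \emph{dormant} if
$\vartheta-\left(\begin{smallmatrix}0&1\\u_\vartheta&0\end{smallmatrix}\right)$
has zero $p$-curvature. It has \emph{label} $i$ at a marked point or a
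node if $u_\vartheta$ takes the value $i^2/4$ there, where
$\vartheta=x\frac d{dx}$ and $x$ is a coordinate on a branch. At a marked
point this is the condition in (\ref{ode}). In \cite{Mo} one speaks of
torally indigenous bundles of radius $\pm i/2$.

Let $Z_{g,\bi}$ be the stack of stable pointed curves with a dormant oper
having labels $\bi$. The next theorem is due to Mochizuki (see
\cite[Introduction, Theorem 1.3, and Chapter II, Theorem 2.8]{Mo}, and
also \cite{Wa1}, \cite{Wa2}).

\begin{theorem}\label{mochizuki}
The stack $Z_{g,\bi}$ is smooth over $\Fp$, and possibly empty. The map
$\pi$ is finite and flat, and it is \'etale over the totally degenerate
curves. Its pullback by a gluing map is the disjoint union, over the
labels at the node, of the corresponding covers for the normalization.
For $(g,n)=(0,3)$, the stack $Z_{0,\bi}$ is a reduced point if $\bi$ is
admissible, and is empty otherwise.
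\end{theorem}

In particular, $d=\deg\pi$ is the number of admissible labelings of a
trivalent graph of genus $g$ whose legs are labeled by $\bi$.

We shall need an explicit equation for dormancy. Put $\partial=d/dx$, and
define differential polynomials in $u=u(x)$ by
\begin{equation}\label{B}
B_0:=0,\qquad B_1:=1,\qquad B_{m+2}:=2B_{m+1}'-B_m''+uB_m .
\end{equation}

\begin{lemma}\label{hasse}
Over any $\Fp$-algebra, $y''=uy$ is dormant if and only if $B_p=0$.
\end{lemma}

\begin{proof}
Write $\partial^m\equiv A_m+B_m\partial$ modulo the left ideal generated
by $\partial^2-u$. Then $A_{m+1}=A_m'+uB_m$ and $B_{m+1}=B_m'+A_m$, so
these $B_m$ satisfy (\ref{B}). Dormancy means that $\partial^p$ kills the
quotient module, on which it has the matrix
$\left(\begin{smallmatrix}A_p&A_{p+1}\\B_p&B_{p+1}\end{smallmatrix}\right)$.
This matrix has trace zero, since the determinant of the module is the
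trivial connection. Hence $2A_p=-B_p'$, and all four entries vanish if
$B_p$ does.
\end{proof}

\subsection{Virasoro coinvariants}

Put $\kappa:=-pc/12$, so that $\kappa\in\Zp$ and $\kappa\equiv1\pmod p$.
The Virasoro relations become
\begin{equation}\label{comm}
[\ell_m,\ell_n]=\frac p2\Big((m-n)\ell_{m+n}
-\frac\kappa2(m^3-m)\delta_{m+n,0}\Big).
\end{equation}
Let $\ell(x):=\sum_n\ell_nx^{-n-2}$. A change of coordinate $\varphi$ over
a $\Q$-algebra acts on $L(c,h_i)$ by an operator $R_\varphi$ such that
(see \cite[Chapters 6 and 8]{FB})
\begin{equation}\label{R}
R_\varphi v_i=v_i,\qquad
R_\varphi\,\ell(x)R_\varphi^{-1}
=\varphi'(x)^2\ell(\varphi(x))-\frac\kappa2\{\varphi,x\}.
\end{equation}
Here rescalings of $x$ act through the integer grading $L_0-h_i$.

We recall how $\V_{g,\bi}$ is described (see \cite{FB}, \cite{DGT1}).
Work locally on the base $S$, and add auxiliary marked points with label
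$1$ until $X\setminus P$ is affine. Choose formal coordinates $x_j$ at the
$P_j$, and an oper $r$ on $X\setminus P$. For Laurent vector fields
$\xi=(\xi_j(x_j)\partial_{x_j})_j$, define an operator on
$\calO_S\otimes\bigotimes_jL(c,h_{i_j})$ by
\begin{equation}\label{ward}
\ell[\xi]:=\sum_j\Res_{x_j=0}\ \xi_j(x_j)
\big(\ell^{(j)}(x_j)-\kappa\,r(x_j)\big)\,dx_j ,
\end{equation}
where $\ell^{(j)}$ acts on the $j$th factor. The sheaf $\V_{g,\bi}$ is a
quotient of this module. Different coordinates are compared by the
operators $R_\varphi$, and an auxiliary point is added by the map
$w\mapsto w\otimes v_1$. Of the relations which define the quotient, we
only use the \emph{Ward identities} on smooth curves: the image of
$\ell[\xi]$ is zero in $\V_{g,\bi}$ if $\xi$ comes from a vector field on
$X\setminus P$.

Suppose that $X\to S$ is smooth, and that $\tau$ is a vector field on $S$.
Lift $\tau$ to $X\setminus P$, and write the lift as
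$\tau+\xi_j\partial_{x_j}$ near $P_j$. The connection is given by
\begin{equation}\label{conn}
\tfrac p2\nabla_\tau=\tfrac p2\,\tau-\ell[\xi].
\end{equation}
Its curvature is scalar, and other choices change it by a scalar one-form.
With the same choices, the \emph{accessory parameter} of an oper $u$ is
\begin{equation}\label{acc}
\theta_\tau(u):=-\sum_j\Res_{x_j=0}\ \xi_j\,(u-r)\,dx_j .
\end{equation}
Two opers with the same labels differ by a cotangent vector of
$\M_{g,n}$. Up to sign, their accessory parameters differ by its pairing
with $\tau$.

The next theorem combines the fusion rules of the minimal model
\cite{Wang} with the factorization theorem (\cite{BFM}, \cite{DGT2}) and
the Chern class formula of \cite{DGT3}.

\begin{theorem}\label{dgt}
In characteristic zero, $\V_{g,\bi}$ is locally free on $\Mb_{g,n}$. Its
rank is the number $d$ of admissible labelings, and
$$
c_1(\V_{g,\bi})=d\Big(\frac c2\lambda+\sum_jh_{i_j}\psi_j\Big)
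-\sum_\Gamma\sum_ih_i\,d_\Gamma(i)\,\delta_\Gamma .
$$
\end{theorem}

\section{Changes of coordinate and the proof of Theorem~\ref{local}}
\label{sect:local}

Fix a label $i$. Applying (\ref{law}) to $u_0x^{-2}$ gives the series
$$
u^\varphi:=u_0\Big(\frac{\varphi'}{\varphi}\Big)^2-\frac12\{\varphi,x\}.
$$

\begin{lemma}\label{orbit}
Let $R$ be an $\Fp$-algebra. An equation (\ref{ode}) over $R$ is dormant
if and only if $u=u^\varphi$ for some $\varphi\in x+x^2R[[x]]$.
\end{lemma}

\begin{proof}
Put $a=\tilde\imath$ and $s_\pm=(1\pm a)/2$. If $u=u^\varphi$, then
$\varphi^{s_\pm}(\varphi')^{-1/2}$ are solutions in $R((x))$ whose
Wronskian is a unit. Hence the $p$-curvature vanishes.

Conversely, suppose that the equation is dormant. It says that $(y,xy')$
is killed by the operator
$$
N:=x\partial-\begin{pmatrix}0&1\\x^2u&1\end{pmatrix},
$$
and dormancy gives $N^p=N$. Thus $R[[x]]^2$ is the direct sum of the
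eigenspaces of $N$ for the eigenvalues in $\Fp$. Modulo $x$, the vectors
$(1,s_\pm)$ have eigenvalues $-s_\pm$. They therefore lift to eigenvectors
$Y_\pm$, and $N$ kills $x^{s_\pm}Y_\pm$. This gives solutions
$y_\pm=x^{s_\pm}(1+O(x))$. As $a$ is invertible, we can write
$y_+/y_-=\varphi^a$ with $\varphi\in x+x^2R[[x]]$. The chain rule for the
Schwarzian derivative now gives
$u=-\frac12\{y_+/y_-,x\}=u^\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
By (\ref{comm}), all the $\ell_n$ preserve $\bL_i$, and they commute on
$\bL_i/p\bL_i$. Since $v_i$ generates this module, $\ell_n$ acts on it by
zero for $n>0$, and $\ell_0$ acts by $ph_i/2\equiv u_0$. So there is a
graded surjection
$$
\alpha:\Fp[u_1,u_2,\dots]\longrightarrow\bL_i/p\bL_i,\qquad
f\mapsto f(\ell_{-1},\ell_{-2},\dots)v_i,
$$
under which $\ell(x)$ is multiplication by $u(x)$.

Let $\varphi=x(1+\sum_{n\geq1}b_nx^n)$, with indeterminate $b_n$, and let
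$$
\beta:\Fp[u_1,u_2,\dots]\longrightarrow\Fp[b_1,b_2,\dots]
$$
be evaluation at $u^\varphi$. Lemma~\ref{orbit} over $\Fp[b_1,b_2,\dots]$
shows that $J_i\subset\ker\beta$. The same lemma over
$\Fp[u_1,u_2,\dots]/J_i$ shows that the projection to this ring factors
through $\beta$. Hence $\ker\beta=J_i$.

For $w\in\bL_i$, let $\gamma(w)$ be the coefficient of $v_i$ in
$R_\varphi w$. The right hand side of (\ref{R}) has coefficients in
$\Zp[b_1,b_2,\dots]$, so $\gamma$ takes values in this ring. Modulo $p$,
taking the coefficient of $v_i$ amounts to evaluating at $u=u_0x^{-2}$.
Comparing (\ref{R}) with (\ref{law}), we find that
$\gamma\circ\alpha=\beta$ modulo $p$. Therefore $\ker\alpha\subset J_i$,
and we have graded maps
\begin{equation}\label{chain}
\Fp[u_n: n\not\equiv0,\pm i\ (\mathrm{mod}\ p)]\longrightarrow
\bL_i/p\bL_i\longrightarrow\Fp[u_1,u_2,\dots]/J_i,
\end{equation}
the second of which is onto.

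Expanding $u^\varphi$ gives
$$
\beta(u_n)=-\tfrac12\,n(n^2-i^2)\,b_n
+(\text{a polynomial in }b_1,\dots,b_{n-1}).
$$
So the $\beta(u_n)$ with $n\not\equiv0,\pm i\pmod p$ are algebraically
independent, and the composite in (\ref{chain}) is injective. The graded
pieces of $\bL_i$ are lattices in those of $L(c,h_i)$. By (\ref{ch}), the
first two terms of (\ref{chain}) thus have the same Hilbert series. It
follows that both maps are isomorphisms.
\end{proof}

\begin{remark}
Since $\ell_{-1}v_1=0$, we have $u_1\in J_1$. A dormant oper with label
$1$ at a point is therefore the same as a dormant oper without a pole
there.
\end{remark}

\section{Coinvariants modulo $p$ and the proof of Theorem~\ref{main}}
\label{sect:main}

Let $S=\mathrm{Spec}\,R$ be \'etale over $\Mb_{g,n}\otimes\Zp$, and small
enough that the choices of Section~\ref{sect:prelim} can be made over $R$.
In particular, $P$ includes the auxiliary points and is relatively ample.
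Define
$$
\bL:=R\otimes\bigotimes_j\bL_{i_j},\qquad
Q:=\bL\Big/\sum_{\xi\in H^0(X\setminus P,\,\omega^{-1})}\ell[\xi]\,\bL .
$$
We begin with two lemmas about this module.

\begin{lemma}\label{finite}
The $R$-module $Q$ is finitely generated.
\end{lemma}

\begin{proof}
Choose $m_0>0$ with $H^1(X,\omega^{-1}(m_0P))=0$. Given $j$ and
$m>m_0+1$, there is a $\xi\in H^0(X\setminus P,\omega^{-1})$ which equals
$x_j^{1-m}\partial_{x_j}$ at $P_j$, and $0$ at the other points, up to
poles of order at most $m_0$. Then $\ell[\xi]-\ell^{(j)}_{-m}$ raises
degrees by less than $m$. By induction on the degree, it suffices to show
that each of the graded $\Zp$-modules
$$
\bL_i\Big/\sum_{m>m_0+1}\ell_{-m}\bL_i
$$
is finitely generated.

By Theorem~\ref{local}, the reduction of this module is the coordinate
ring of the scheme of dormant equations (\ref{ode}) with $u_m=0$ for
$m>m_0+1$. Over $\F$, such an equation has a nonzero solution
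$y\in\F(x)$, by Cartier's theorem. Then $u=y''/y$ is $O(x^{-2})$ at
infinity, and so $u_m=0$ for all $m\geq1$. The scheme is therefore of
finite type with a single point, and its coordinate ring is finite
dimensional. Nakayama's lemma, applied in each degree, finishes the proof.
\end{proof}

\begin{lemma}\label{fiber}
The module $Q/pQ$ is the coordinate ring of the pullback of $Z_{g,\bi}$
to $S$.
\end{lemma}

\begin{proof}
By Theorem~\ref{local}, $\bL/p\bL$ is the coordinate ring of the scheme of
tuples $(u^{(j)})$ of dormant opers on the formal discs, with the given
labels. Since $\kappa\equiv1$, the operator $\ell[\xi]$ is multiplication
by the function $\sum_j\Res\xi_j(u^{(j)}-r)dx_j$. Thus $Q/pQ$ is the
coordinate ring of the closed subscheme on which all of these functions
vanish.

Consider a tuple over an arbitrary $R/pR$-algebra, and let $m$ be large.
The quadratic differentials $(u^{(j)}-r)dx_j^2$ define a class in
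$H^1(X,\omega^2(-mP))$. By Serre duality, this module is dual to the
projective module $H^0(X,\omega^{-1}(mP))$ under the residue pairing. So
our functions vanish if and only if, for every large $m$, a section of
$\omega^2$ on $X\setminus P$ agrees with these differentials modulo
$x_j^m$. This section is unique and independent of $m$, because
$H^0(X,\omega^2(-mP))=0$. Adding it to $r$ gives an oper on $X$ with
expansions $u^{(j)}$.

The $p$-curvature of this oper is a section of a vector bundle which
vanishes to infinite order along the ample divisor $P$. Hence it is zero.
Conversely, a dormant oper on $X$ has dormant expansions. Finally, by the
remark in Section~\ref{sect:local}, the auxiliary points make no
difference.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $V$ be the projective $R[1/p]$-module of sections of $\V_{g,\bi}$. The
natural map $\bL\to V$ kills each $\ell[\xi]\bL$. Indeed, it does so over
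the dense open set of smooth curves, by the Ward identities, and $V$ is
torsion free. We obtain a map $Q\to V$ which is onto after inverting $p$.

Let $s\in S$ be a point of characteristic $p$. By Lemma~\ref{fiber} and
Theorem~\ref{mochizuki}, the fiber of $Q$ at $s$ has dimension $d$. By
Lemma~\ref{finite}, the localization $Q_s$ is then generated by $d$
elements. Their images span the generic fiber of $V$, which has dimension
$d$ by Theorem~\ref{dgt}. They are therefore linearly independent. So
$Q_s$ is free, and it injects into $V_s$. The image $Q'$ of $Q$ in $V$ is
thus a projective $R$-module with
$$
Q'[1/p]=V,\qquad Q'/pQ'=Q/pQ.
$$

We check that nothing depends on our choices. By the residue theorem, the
relations which define $Q$ do not depend on $r$. By (\ref{R}), a change of
coordinates over $R$ preserves $\bL$. Modulo $p$ it fixes $1$ and
transforms $u$ by (\ref{law}), so it respects the identification in
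Lemma~\ref{fiber}. Adding an auxiliary point gives an inclusion of one
module $Q'$ in another. It is an equality after inverting $p$, and modulo
$p$ it is the identity map of the ring in Lemma~\ref{fiber}. By
Nakayama's lemma it is an equality. Hence the modules $Q'$, and the
isomorphisms of Lemma~\ref{fiber}, descend to $\Mb_{g,n}$.

Finally, if $X\to S$ is smooth, then $\tau$ lifts to $X\setminus P$ over
$R$. The operator (\ref{conn}) then preserves $\bL$, and modulo $p$ it is
multiplication by the function (\ref{acc}).
\end{proof}

\section{The discriminant and the proofs of Theorems~\ref{mass}
and~\ref{split}}\label{sect:disc}

\begin{proof}[Proof of Theorem~\ref{mass}]
The divisor $\calS_{g,\bi}$ is cut out by the determinant of the trace
form of $\pi_*\calO_{Z_{g,\bi}}$. By Theorem~\ref{main}, this is a section
of $(\det\V_{g,\bi})^{-2}$ on the special fiber. By
Theorem~\ref{mochizuki} it does not vanish at any totally degenerate
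curve, and the closure of every stratum contains such a curve.

It remains to carry the formula of Theorem~\ref{dgt} over to
characteristic $p$. Both of its sides are now defined on the smooth stack
$\Mb_{g,n}\otimes\Zp$. They agree on the generic fiber, so they differ by
a multiple of the special fiber, which is irreducible and principal.
\end{proof}

The next argument is the familiar formal diagonalization of a singularly
perturbed system, with $p$ as the small parameter.

\begin{proof}[Proof of Theorem~\ref{split}]
We work near a closed point, on a $p$-adically complete affine \'etale
chart which has coordinates $t_1,\dots,t_{3g-3+n}$, and over whose special
fiber $\pi$ is split. The $d$ dormant opers at the point differ by nonzero
cotangent vectors. After enlarging the residue field and shrinking, we can
therefore find a constant linear combination $\tau$ of the
$\partial/\partial t_m$ such that the $d$ values of $\theta_\tau$ differ
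by units.

Choose a basis of $\V_{g,\bi}$ which lifts the idempotents of
$\pi_*\calO_{Z_{g,\bi}}$, and write
$D:=\frac p2\nabla_\tau=\frac p2\tau+\Theta$. By Theorem~\ref{main},
the matrix $\Theta$ is diagonal modulo $p$, with these $d$ values as its
entries. A $D$-stable line subbundle must reduce to a coordinate line, say
the first. Write $\Theta$ in blocks of sizes $1$ and $d-1$. The line
spanned by the column $(1,y)$ is $D$-stable if and only if
$$
(\Theta_{22}-\Theta_{11})\,y
=y\,\Theta_{12}\,y-\Theta_{21}-\tfrac p2\,\tau(y).
$$
The matrix on the left is invertible. The right hand side is a $p$-adic
contraction on the set of $y\equiv0\pmod p$, so there is exactly one such
solution. This gives a unique decomposition into $D$-stable lines.

Let $e$ be the projection on one of them, and put
$D_m:=\frac p2\nabla_{\partial/\partial t_m}$. The commutator $[D,D_m]$ is
scalar and $[D,e]=0$. Hence the linear endomorphism $\eta:=[D_m,e]$
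commutes with $D$. In a basis adapted to the decomposition, the diagonal
entries of $\eta$ are zero. Each other entry $\eta_{ab}$ satisfies
$\frac p2\tau(\eta_{ab})+\varepsilon\eta_{ab}=0$ with $\varepsilon$ a
unit, so it is divisible by every power of $p$. Thus $\eta=0$, and the
lines are stable under every $D_m$.
\end{proof}

\section{Gaudin operators and the proof of Theorem~\ref{nef}}
\label{sect:nef}

The plan is to make $\pi_*\calO_{Z_{0,\bi}}$ act faithfully on a vector
space which does not depend on the curve. We use the Gaudin model. Its
relation to opers in characteristic zero goes back to \cite{FFR}, and its
Bethe ansatz modulo $p$ was studied in \cite{Va}.

\subsection{The Gaudin oper}

In this subsection we work over $\F$, with $g=0$ and $G=\SL_2$. Let $V_a$
be the $a$-dimensional space of symmetric tensors in
$(\F^2)^{\otimes(a-1)}$. It is a simple $G$-module for $a\leq p$. Put
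$a_j:=\tilde\imath_j$, and
$$
M:=V_{a_1}\otimes\cdots\otimes V_{a_n},\qquad
E:=\mathrm{image}\,(M^G\to M_G),
$$
where $M^G$ and $M_G$ are the invariants and the coinvariants. Every
$G$-endomorphism of $M$ acts on $E$. It acts by zero if its matrix
coefficients between invariant vectors and invariant linear forms all
vanish.

Let $\Omega:=e\otimes f+f\otimes e+\frac12h\otimes h$, and let
$\Omega_{jl}$ be its action on the factors $j$ and $l$. For
$I\subset\{1,\dots,n\}$, define
$$
C_I:=-\frac12\sum_{j\in I,\ l\notin I}\Omega_{jl}\ \in\End(E).
$$

\begin{lemma}\label{basis}
For each trivalent tree with $n$ legs, $E$ has a basis indexed by the
admissible labelings which extend $\bi$. If an edge separates $I$ from its
complement and carries the label $i$, then $C_I$ acts on the corresponding
basis vector by $(i^2-1)/4$.
\end{lemma}

\begin{proof}
The image of invariants in coinvariants is an additive functor, and it
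vanishes on every nontrivial indecomposable module. For odd $a,b<p$, the
module $V_a\otimes V_b$ is the direct sum of the $V_{a'}$ for which the
labels of $a,b,a'$ are admissible ($a'<p$ odd), and of a negligible
tilting module. Negligible tilting modules form a tensor ideal among the
tilting modules, and they have no trivial summand (see \cite{GM}).
Decomposing $M$ step by step along the tree now gives the basis. On $M^G$,
the operator $C_I$ is half the Casimir operator of the factors in $I$.
Half the Casimir operator acts on $V_a$ by $(a^2-1)/4$.
\end{proof}

For distinct points $z_1,\dots,z_n$ of the affine line, define
\begin{equation}\label{gaudin}
U(x):=\sum_j\frac{a_j^2-1}{4(x-z_j)^2}
+\sum_{j<l}\frac{\Omega_{jl}}{(x-z_j)(x-z_l)} .
\end{equation}
Its residues are the Gaudin operators
$\sum_{l\neq j}\Omega_{jl}/(z_j-z_l)$. They commute, because
$[\Omega_{jl},\Omega_{jm}+\Omega_{lm}]=0$. So we may substitute $U$ for
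$u$ in (\ref{B}). The recursion in the next proof is the rank two case of
the MacMahon identity for Manin matrices (see \cite{CFR}).

\begin{lemma}\label{steinberg}
The operator $B_p(U)$ acts on $E$ by zero.
\end{lemma}

\begin{proof}
Adjoin a factor $\F^2$ with index $0$, and put
$K:=\sum_j\Omega_{0j}/(x-z_j)$. We have
$\Omega_{0j}^2+\Omega_{0j}=(a_j^2-1)/4$, and
$\Omega_{0j}\Omega_{0l}+\Omega_{0l}\Omega_{0j}=\Omega_{jl}$ for $j\neq l$.
Hence
$$
K^2-K'=U.
$$
Now adjoin $m$ factors $\F^2$, with corresponding operators
$K_1,\dots,K_m$. We regard
$$
T_m:=(\partial+K_1)\cdots(\partial+K_m)
$$
as a matrix on $(\F^2)^{\otimes m}$ whose entries are differential
operators with coefficients in $\End(M)$. Let $\epsilon_s$ be the
contraction of the factors $s$ and $s+1$ by the symplectic form. Since $K$
is traceless on $\F^2$, we have $\epsilon_sK_s=-\epsilon_sK_{s+1}$.
Therefore
\begin{equation}\label{manin}
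\epsilon_s(\partial+K_s)(\partial+K_{s+1})
=\epsilon_s(\partial-K_{s+1})(\partial+K_{s+1})
=(\partial^2-U)\,\epsilon_s .
\end{equation}
It follows that $T_m$ preserves each $\ker\epsilon_s$. In particular, it
preserves $V_{m+1}$ and $\F^2\otimes V_m$.

Let $\sigma_m$ be the trace of $T_m$ on $V_{m+1}$. Its trace on
$\F^2\otimes V_m$ is $2\partial\,\sigma_{m-1}$. The exact sequence
$$
0\longrightarrow V_{m+1}\longrightarrow\F^2\otimes V_m
\overset{\epsilon_1}{\longrightarrow}V_{m-1}\longrightarrow0
$$
and (\ref{manin}) give
$$
\sigma_m=2\partial\,\sigma_{m-1}-(\partial^2-U)\,\sigma_{m-2},
\qquad\sigma_0=1,\quad\sigma_1=2\partial .
$$
Comparing with (\ref{B}), we see that the term of order zero in
$\sigma_m$ is $B_{m+1}(U)$.

Thus $B_p(U)$ is the partial trace over $V_p$ of a $G$-endomorphism of
$V_p\otimes M$. Contracting this endomorphism with an invariant vector and
an invariant linear form on $M$ gives a $G$-endomorphism of the simple
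module $V_p$. That is a scalar, and its trace is zero because
$\dim V_p=p$.
\end{proof}

\begin{proposition}\label{embed}
On $\Mb_{0,n}\otimes\F$, there is a homomorphism of algebras
$$
\pi_*\calO_{Z_{0,\bi}}\longrightarrow\End(E)\otimes\calO
$$
which is injective on every fiber. If a curve has a node separating $I$
from its complement, then the image of the fiber at that curve contains
$C_I$.
\end{proposition}

\begin{proof}
Let $\omega_{jl}$ be the section of $\omega(P_j+P_l)$ on the universal
stable curve with residues $1$ at $P_j$ and $-1$ at $P_l$. Since
$C_{\{j\}}=(a_j^2-1)/4$, formula (\ref{gaudin}) can be written on $E$ as
\begin{equation}\label{extend}
U(x)\,dx^2=-\frac12\sum_{j<l}\Omega_{jl}\,\omega_{jl}^2 .
\end{equation}
The right hand side is defined over all of $\Mb_{0,n}$. Its coefficients,
in a local basis of the direct image of $\omega^2(2P)$, commute over the
dense set of smooth curves. So they generate a commutative subalgebra
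$\mathcal B\subset\End(E)\otimes\calO$.

The oper $y''=0$ also extends to all stable curves of genus zero, with
label $1$ at every marked point and node. This is Theorem~\ref{mochizuki}
with all labels equal to $1$, in which case $\pi$ has degree one. Adding
(\ref{extend}) to it gives an oper over $\mathrm{Spec}\,\mathcal B$ with
labels $\bi$. At a node which separates $I$ from its complement, this oper
has $u_\vartheta=\frac14+C_I$. By Lemmas~\ref{hasse} and~\ref{steinberg},
it is dormant over the generic point of $\Mb_{0,n}$. As $\mathcal B$ is
torsion free, it is dormant everywhere. We obtain a surjection
$\pi_*\calO_{Z_{0,\bi}}\to\mathcal B$, and the last assertion follows.

We can now write $E\otimes\calO=\pi_*\mathcal G$ for a coherent sheaf
$\mathcal G$ on $Z_{0,\bi}$. Since $\pi$ is finite and $\pi_*\mathcal G$
is locally free, $\mathcal G$ is maximal Cohen-Macaulay. Since
$Z_{0,\bi}$ is smooth, $\mathcal G$ is locally free. The points of
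$Z_{0,\bi}$ over a totally degenerate curve are the admissible labelings
of its tree, and they are distinguished by the values of $u_\vartheta$ at
the nodes. By Lemma~\ref{basis}, each of them lies in the support of
$\mathcal G$. Every component of $Z_{0,\bi}$ contains such a point, since
$\pi$ is finite and flat. So $\mathcal G$ has positive rank everywhere,
and each fiber of $\pi_*\calO_{Z_{0,\bi}}$ acts faithfully on $E$.
\end{proof}

\subsection{Positivity}

By Proposition~\ref{embed}, the dual of $\pi_*\calO_{Z_{0,\bi}}$ is
globally generated. Its determinant is the pullback of the Pl\"ucker line
bundle under the map to a Grassmannian which sends a curve to the
corresponding subalgebra of $\End(E)$.

\begin{lemma}\label{ample}
Let $H$ be a finite sum of classes $H_{0,\bi}$ on $\Mb_{0,n}\otimes\F$.
If $H$ has positive degree on every F-curve, then it is ample.
\end{lemma}

\begin{proof}
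Each summand is base point free. If $H$ is not ample, there is therefore
an irreducible complete curve $Y$ along which, for every summand, the
subalgebra of $\End(E)$ is constant. Some forgetful map to $\Mb_{0,4}$ is
nonconstant on $Y$, and hence onto. So $Y$ meets two boundary divisors,
given by subsets $I$ and $J$, such that the four sets
$$
I_1=I\cap J,\qquad I_2=I\setminus J,\qquad I_3=J\setminus I,\qquad
I_4=(I\cup J)^c
$$
are nonempty. By Proposition~\ref{embed}, $C_I$ and $C_J$ commute for
every summand.

Let $F$ be an F-curve whose moving component separates the marked points
into these four sets. Fix a summand. Let $\mathcal C\subset\End(E)$ be the
algebra generated by $C_I$, $C_J$, and the operators $C_{I'}$ of the nodes
which persist along $F$. The latter commute with one another and with
$C_I$ and $C_J$, by Lemma~\ref{basis}. So $\mathcal C$ is commutative. By
the same lemma it contains all diagonal matrices in some basis, and hence
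$\dim\mathcal C=\dim E=d$.

On the moving component, the coefficients of (\ref{extend}) are linear
combinations of the six operators
$\Omega^{ab}:=\sum_{j\in I_a,\,l\in I_b}\Omega_{jl}$. These lie in
$\mathcal C$, because
$$
\Omega^{ab}=C_{I_a\cup I_b}-C_{I_a}-C_{I_b},\qquad
\sum_{b\neq a}\Omega^{ab}=-2C_{I_a},
$$
and because complementary sets give the same operator. On every other
component, (\ref{extend}) is determined by the operators $C_{I'}$ of its
three special points. So at each point of $F$ our $d$-dimensional
subalgebra lies in $\mathcal C$, and hence equals $\mathcal C$. Every
summand thus has degree zero on $F$, which is a contradiction.
\end{proof}

To pass to higher genus we use a theorem of Gibney, Keel and Morrison
\cite[Theorem 0.3]{GKM}. The \emph{flag locus} is the image of the finite
map $\Mb_{0,g+n}\to\Mb_{g,n}$ which attaches a nodal rational curve at
each of $g$ marked points. It is a point if $g+n\leq3$.

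\begin{theorem}\label{bridge}
In characteristic zero, a divisor on $\Mb_{g,n}$ is nef if it has
nonnegative degree on every F-curve and is nef on the flag locus.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{nef}]
On a proper scheme over $\Zp$, a line bundle which is nef (resp. ample) on
the special fiber is nef (resp. ample) on the generic fiber. By
Theorem~\ref{main} and Proposition~\ref{embed}, the bundle
$\V_{0,\bi}^\vee$ is globally generated on the special fiber. Applying
this principle to $\calO(1)$ on its projectivization proves (1).

The degree of $H_{g,\bi}$ on an F-curve can be computed modulo $p$. By the
gluing property in Theorem~\ref{mochizuki}, it is a positive multiple of a
sum of such degrees on $\Mb_{0,4}$ or $\Mb_{1,1}$. The sum runs over the
labelings of the nodes which are admissible at all the other components.
On each of these two spaces, the opers with given labels form a torsor
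under the logarithmic cotangent bundle $\mathcal L$, a line bundle of
positive degree. A finite flat subscheme of degree $d'$ of this torsor is
locally cut out by a monic polynomial. Its algebra of functions is
therefore filtered with quotients $\mathcal L^{-m}$, for $0\leq m<d'$. The
corresponding term of the sum is
\begin{equation}\label{degree}
\binom{d'}{2}\deg\mathcal L\ \geq\ 0 .
\end{equation}
The gluing property also shows that, modulo $p$, the pullback of
$H_{g,\bi}$ to $\Mb_{0,g+n}$ is a sum of classes of genus zero. So this
pullback is nef in both characteristics, and Theorem~\ref{bridge} gives
(2).

Suppose that $H_{g,\bi}$ has positive degree on every F-curve. Then the
same is true of its pullback to $\Mb_{0,g+n}$. By Lemma~\ref{ample} the
pullback is ample modulo $p$, and hence in characteristic zero. If $H'$ is
ample and $\varepsilon>0$ is small and rational, Theorem~\ref{bridge} now
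shows that $H_{g,\bi}-\varepsilon H'$ is nef. Thus $H_{g,\bi}$ is ample.
The converse is clear.

Finally, let $n=0$. By (\ref{degree}), we need one labeling with
$d'\geq2$ for each F-curve. If the moving component has genus one, give
every node the label $1$. Then $d'=k\geq2$. Otherwise, give every node the
label $i$ with $\tilde\imath=3$. Both $(i,i,i)$ and $(i,i,1)$ are
admissible, so again $d'\geq2$. This proves (3).
\end{proof}

\section{A conjecture for composite $2k+1$}\label{sect:conj}

The statement of Theorem~\ref{nef} concerns characteristic zero, and it
makes sense for every $(2,2k+1)$ model. Our proof needs a field of
characteristic $2k+1$, and it says nothing when this number is composite.
We expect that the restriction is a feature of the method only.

\begin{conjecture}
For every $k\geq2$ and every tuple of labels, the bundle of conformal
blocks of the $(2,2k+1)$ minimal model is a nef vector bundle on
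$\Mb_{0,n}$.
\end{conjecture}

\end{document}
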